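# Singularity of Liouville eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the Liouville measure of a Gaussian Free Field on a planar domain, and let $(f_n)$ be the eigenfunctions of the associated Liouville Brownian motion. Berestycki and Wong conjectured that the probability measures $f_n^2M$ converge in probability to the normalized Liouville measure. We prove that this is false for every $\gamma\in(0,2)$. If the index is drawn uniformly among the first $n$, every limit in law of these measures is almost surely singular with respect to $M$. In particular, Liouville quantum gravity is never quantum ergodic, however small $\gamma$ is.

## 1. Introduction

Two-dimensional Liouville quantum gravity studies the formal metric tensor $e^{\gamma X(x)}dx^2$, where $X$ is a Gaussian Free Field (GFF) on a domain $D$ and $\gamma\in(0,2)$. Its volume form is the Liouville measure $M$, a Gaussian multiplicative chaos [K, RV]. Its diffusion, the Liouville Brownian motion, was built by Garban, Rhodes and Vargas [GRV] and by Berestycki [B1]. One aim of [GRV] was to make the geometry accessible through the generator $e^{-\gamma X}\Delta$ of this process, the Liouville Laplacian.

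On a bounded domain this operator has discrete spectrum [AK], as it does on the torus [MRVZ]. Berestycki and Wong [BW] proved a Weyl law for the eigenvalues, and the heat trace is studied further in [BK]. The basic question about the eigenfunctions is whether they spread over the surface at high energy. Guided by simulations and by the analogy with hyperbolic surfaces, Berestycki and Wong conjectured that they do ([BW, Section 1.2]; see also [B2]): for every $\gamma\in(0,2)$,
$$f_n^2\,M\longrightarrow M/M(D)\quad\text{weakly, in probability.}\tag{1.1}$$

We show that (1.1) fails for every $\gamma\in(0,2)$. The failure concerns typical eigenfunctions: their mass concentrates, on the macroscopic scale, on sets of arbitrarily small Liouville area (Theorem 2.1).

This agrees with the physics of two-dimensional disordered conductors, whose eigenfunctions are predicted to be multifractal at weak disorder [FE] and localized at large scales [AALR]. For the lattice Anderson model with independent uniform potentials, pure point spectrum at every disorder is announced in the preprint [O], which we do not use. In our problem the disorder is a singular measure, it is correlated at all scales, and the energy tends to infinity.

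The proof starts from Lloyd's observation [L] that averaging a resolvent over a Cauchy potential has the same effect as adding absorption. We extract from the GFF a hierarchy of bounded perturbations which have this property up to summable errors. We then reveal them outward from a small square. The unrevealed ones absorb all the flux emitted by the square, and each influences the spectral measure of the square in proportion to the flux it absorbs. A planar annulus of large modulus has large resistance, so these influences accumulate until the spectral measure is carried by an unlikely event.

This last step is in the spirit of the Mermin–Wagner theorem, of strong disorder for two-dimensional directed polymers [CH, CSY], and of work on the vertex-reinforced jump process [SZ, S, KP]. We also use Lindeberg's replacement method, an estimate of Combes–Thomas type and Wegner's averaging argument [W].

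We do not prove that the limits are point masses, and we do not address eigenvalue spacings.

## 2. Liouville eigenfunctions on a planar domain

We first state the result. We then prove an estimate for small random perturbations of a fixed measure and apply it to $M$. Two technical ingredients are proved in the appendices.

### 2.1. Basic notation and terminology

*Basics.* A dyadic square $Q$ of generation $n$ has side $\ell_Q=2^{-n}$ and center $x_Q$. For complex vectors, $g\cdot g'$ is the bilinear product. For matrices, $\langle\cdot,\cdot\rangle$ is the entrywise bilinear pairing and $\|\cdot\|$ is the Hilbert–Schmidt norm, so that $\|gg^T\|=|g|^2$. Constants $c,C>0$ depend only on $\gamma$.

*The Liouville spectrum.* Let $D$ be bounded and simply connected, let $X$ be the Dirichlet GFF on $D$ with covariance $-\ln|x-y|+O(1)$, and let $M=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma X_\epsilon}dx$. Almost surely there is a real orthonormal basis $(f_n)_{n\ge1}$ of $L^2(M)$ such that
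$$f_n\in H^1_0(D),\qquad -\Delta f_n=\lambda_nf_nM,\qquad 0<\lambda_1\le\lambda_2\le\cdots,\qquad \sum_n\lambda_n^{-2}<\infty$$
(see [AK, B2]). Set $\nu_n=f_n^2M$ and $\mathcal N(\lambda)=\#\{n:\lambda_n\le\lambda\}$. The Weyl law [BW, Theorem 1.1] states that $\mathcal N(\lambda)/\lambda$ converges in probability to a positive constant times $M(D)$.

### 2.2. Main result

For a probability measure $\nu$ on $\bar D$, set
$$\mathcal O_N(\nu)=\sum_U\min\big(\nu(U),M(U)\big),$$
where $U$ runs over the open dyadic squares of generation $N$.

**Theorem 2.1.** *Let $\gamma\in(0,2)$, and let $j_n$ be uniform on $\{1,\dots,n\}$ and independent of $X$. Then*
$$\lim_{N\to\infty}\limsup_{n\to\infty}\mathbb E\big[\mathcal O_N(\nu_{j_n})\big]=0.\tag{2.1}$$
*Consequently:*

1. *Every subsequential limit in law $(M,\nu)$ of $(M,\nu_{j_n})$ satisfies $\nu\perp M$ almost surely. In particular, (1.1) is false.*
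2. *Almost surely, for every $\epsilon>0$ there is a set of integers of upper density at least $1-\epsilon$ along which every weak limit of $(\nu_j)$ is singular with respect to $M$.*
3. *$\int|f_{j_n}|\,dM\to0$ in probability.*

By item 2, almost surely no subsequence of positive lower density equidistributes.

### 2.3. Complex potentials

Fix a finite measure $m$ on $D$ such that $H^1_0(D)$ maps compactly into $L^2(m)$, and write $\|g\|_B^2=\int_B|g|^2dm$. A *potential* is a function $V$ with values in the complex symmetric $p\times p$ matrices, of operator norm at most $100$, whose imaginary part is uniformly positive definite. Scalars are viewed as multiples of the identity.

For $\psi\in L^2(m;\mathbb C^p)$, the Lax–Milgram lemma gives a unique solution $g=G_V\psi\in H_0^1(D;\mathbb C^p)$ of
$$-\Delta g-Vg\,m=\psi\,m.\tag{2.2}$$
Testing against $\bar g$ gives the flux identity
$$\operatorname{Im}\int\bar\psi\cdot g\,dm=\int\bar g\cdot(\operatorname{Im}V)g\,dm.\tag{2.3}$$

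A *source* is a vector $h=(h_1,\dots,h_p)$ of real functions that are orthonormal in $L^2(m)$. No constant will depend on $p$. Set $F(V)=\int h\cdot G_Vh\,dm$. If $g_i=G_{V_i}h$, then
$$g_1-g_2=G_{V_1}\big((V_1-V_2)g_2\big),\qquad F(V_1)-F(V_2)=\int g_1\cdot(V_1-V_2)g_2\,dm.\tag{2.4}$$
If $V_1=V_2$ off a set $B$ and $\operatorname{Im}V_1\ge\eta$ on $B$, then (2.3) and (2.4) give
$$\|g_1\|_B\le C\eta^{-1}\|g_2\|_B,\qquad |F(V_1)-F(V_2)|\le C\eta^{-1}\|g_2\|_B^2.\tag{2.5}$$

### 2.4. Cells and blocks

Two constants $\alpha\in(0,1)$ and $A\ge10$, depending only on $\gamma$, are fixed in Appendix B. A *cell* is a pair $\kappa=(Q,k)$, where $Q$ is a dyadic square and the integer $k$ is the *level*. Levels are always larger than a sufficiently large constant. When discussing one cell, we put the origin at $x_Q$ and take $\ell_Q$ as unit of length. Masses are not rescaled, so (2.2) is unchanged.

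Let $a_k=2-1/k$ and $B_\kappa=B(0,a_{k+1})$. Cut the annulus between the radii $a_k$ and $a_{k+1}$ into $k+1$ concentric *rings* of equal width. We call $m$ *regular* for $\kappa$ if, for $|x|\le3$ and $r\le1$,
$$e^{-\sqrt k}r^{1/\alpha}\le m(B(x,r))\le e^{\sqrt k}r^\alpha,\qquad m(B(x,k^{-50}))\ge1.\tag{2.6}$$
A ring is *tame* if $m(B(x,r))\le k^{2A}r^\alpha$ for all $x$ in the ring and all $r\le k^{-5}$.

A *block* $b$ is a cell together with one of its rings. It is *weak* if this is the innermost ring, and *strong* otherwise. Its strength is
$$\eta_b=\eta_k:=e^{-k/10}\ \text{ if $b$ is weak},\qquad \eta_b=\sigma_k:=k^{-30}\ \text{ if $b$ is strong}.$$

Let the ring have inner radius $a$ and width $(k+5)d$, so that $d\asymp k^{-4}$. For $0\le i\le k$, let $\chi_i$ be a smooth cutoff equal to $1$ on $B(0,a+(i+1)d)$ and to $0$ outside $B(0,a+(i+\frac32)d)$, with derivatives of order $q\le4$ bounded by $Ck^{4q}$. Set $\chi_{k+1}=\mathbf 1_{B_\kappa}$. Then $\chi_{i+1}=1$ within distance $2k^{-5}$ of the support of $\chi_i$. Define
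$$\phi^{(j)}=\sum_{i=j}^k2^{-i}\chi_i\quad(1\le j\le k),\qquad\phi^{(k+1)}=0,\qquad\phi=\phi_b=\phi^{(1)}.$$

Let $\beta_{n,l}(x)=\beta(2^nx-l)$, $l\in\mathbb Z^2$, be a smooth partition of unity, with $\beta\ge0$ supported in $[-1,1]^2$. We keep only the $l$ for which the support meets $B(0,2)$. Let $n_w$ and $n_s$ be the least integers such that $2^{\alpha n_w}\ge e^{2\sqrt k}$ and $2^{\alpha n_s}\ge k^{3A}$.

The next two lemmas are proved in Appendix A. In both, $m$ is regular for $\kappa$ and $g$ solves (2.2).

**Lemma 2.2.** *Suppose that the $k^{-5}$-neighborhood $U^+$ of a set $U$ lies in $B_\kappa$. Then*
$$\int_U(|g|^2+|\nabla g|^2)\,dx+\|g\|_U^2\le C\big(\|g\|_{U^+}^2+\|\psi\|_{U^+}^2\big).$$
*If $\psi=0$ and $\operatorname{Im}V\ge k^{-31}$ on $U^+$, then $C$ can be replaced by $e^{-10k}$.*

**Lemma 2.3.** *Let $b$ be a block of $\kappa$ and let $n=n_w$. There are vectors $g_l\in\mathbb C^p$ such that*
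$$\sum_l\int\beta_{n,l}\,\phi\,|g-g_l|^2dm\le\frac1k\int(\phi+2^{-k}\mathbf 1_{B_\kappa})(|g|^2+|\psi|^2)\,dm.$$
*The same holds with $n=n_s$ if the ring of $b$ is tame, $\psi=0$ on $B_\kappa$, and $\operatorname{Im}V\ge k^{-31}$ on $\{\chi_1=1\}$.*

We now attach a random function to each block. Let $\zeta$ have the Cauchy density $c_b(\zeta)=\eta_b/(\pi(\zeta^2+\eta_b^2))$. Set
$$\Lambda_j=2^j\sigma_k,\qquad e_j(\zeta)=\exp\big(-(\zeta^2+\eta_b^2)/\Lambda_j^2\big).$$
Choose $J\in\{1,\dots,k+1\}$ with $\mathbb P(J\le j\mid\zeta)=e_j(\zeta)\mathbf 1_{\{|\zeta|\le k\Lambda_j\}}$ for $j\le k$, and put $W_b=\zeta\phi^{(J)}$.

The *fine variables* $u_0,u_{n,l},v_{n,l}$, $1\le n\le k$, are uniform on $[-1,1]$ and independent of each other and of $(\zeta,J)$. With $\delta_n=2^{-5n}/k$, set
$$u=\delta_0u_0+\sum_{n,l}\delta_nu_{n,l}\beta_{n,l},\qquad v=\sum_{n,l}\delta_nv_{n,l}\beta_{n,l},\qquad\Psi_b=(1+v)W_b+\eta_b\phi u.$$
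The $C^4$ norms of $u$ and $v$ are at most $C/k$. Hence
$$|\Psi_b|\le k^{-28},\qquad\|\Psi_b\|_{C^4}\le Ck^{16}\big(\min(|\zeta|,k\sigma_k)+\eta_b\big).\tag{2.7}$$

To make $b$ *absorbing* means to replace $W_b$ by $i\eta_b\phi$. The following approximate form of Lloyd's formula says that this is almost the same as averaging over $W_b$. Let $\Pi_j$ be the rectangle $\{|\operatorname{Re}\zeta|\le k\Lambda_j,\ 0\le\operatorname{Im}\zeta\le\Lambda_j\}$. Let $\mathcal W$ be the set of functions $\zeta\phi^{(j)}$ and $\zeta\phi^{(j+1)}$ with $1\le j\le k$ and $\zeta\in\Pi_j$.

**Lemma 2.4.** *Let $m$ be regular for $\kappa$ and let $h=0$ on $B_\kappa$. Let $V(W)(x)$ be an entire function of $W(x)$, locally bounded uniformly in $x$. Suppose that for $W\in\mathcal W$, $V(W)$ is a potential with $\operatorname{Im}V(W)\ge c(\eta_{k+1}+\operatorname{Im}W)$ on $B_\kappa$. Then*
$$\big|\mathbb EF(V(W_b))-F(V(i\eta_b\phi))\big|\le C2^{-k}\eta_{k+1}^{-2}\inf_{W\in\mathcal W}\|G_{V(W)}h\|_{B_\kappa}^2.$$

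*Proof.* Put $\Delta_j(\zeta)=F(V(\zeta\phi^{(j)}))-F(V(\zeta\phi^{(j+1)}))$, which is holomorphic in $\Pi_j$. By telescoping,
$$\mathbb EF(V(W_b))=F(V(0))+\sum_{j=1}^k\int_{-k\Lambda_j}^{k\Lambda_j}c_be_j\Delta_j\,d\zeta.$$
Move each integral to the other three sides of $\Pi_j$. Since $e_j(i\eta_b)=1$, the pole contributes $\Delta_j(i\eta_b)$. These contributions and $F(V(0))$ add up to $F(V(i\eta_b\phi))$.

Let $E$ be $\eta_{k+1}^{-2}$ times the infimum in the statement. By (2.5), $|\Delta_j|\le CE$, and $\|G_{V(W)}h\|_{B_\kappa}^2\le CE$ for all $W\in\mathcal W$. On the three sides, $\int|c_b|\,|d\zeta|\le C2^{-j}$ and $|e_j|\le e$. This handles the term $j=k$. On the vertical sides, $|e_j|\le e^{1-k^2}$.

On the top side with $j<k$, the two potentials differ only on the support of $\chi_j$. Both have imaginary part at least $c\Lambda_j2^{-j-1}\ge k^{-31}$ on $\{\chi_{j+1}=1\}$. So (2.4) and Lemma 2.2 give $|\Delta_j|\le Ce^{-10k}E$. ∎

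### 2.5. Block systems

We return to the coordinates of $D$, translated so that a given point is the origin. Fix $r_0<r_1$ with $B(0,4r_1)\subset D$ and $L:=\ln(r_1/r_0)\ge1$. Let $m^\circ$ be the restriction of $m$ to $B(0,2r_1)$.

A *block system* for $m$ is a finite set of cells with levels in $[k_0,k_1]$. Each cell carries its weak block and one strong block, and some cells are declared *terminal*. We require the following.

1. For each cell, $m$ is regular, the ring of the strong block is tame, and $B(x_Q,4\ell_Q)\subset\{r_0/2<|x|<2r_1\}$.
2. The squares of level $k$ have disjoint interiors, and no point lies in more than $k$ of their discs $B_\kappa$.
3. Each cell $(Q,k)$ with $k<k_1$ has a *parent* $(Q',k+1)$ in the system, with $Q'\supseteq Q$.
4. The terminal squares cover $\{r_0\le|x|\le r_1\}$.
5. The Hilbert–Schmidt norm of $(-\Delta)^{-1}$ on $L^2(m^\circ)$ is at most $e^{\sqrt{k_1}}$.

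The weak block of the parent of $\kappa$ has $\phi\ge1/2$ on $B_\kappa$. With $A'=50A/\alpha$, the *cost* of the system is
$$\mathcal C=\frac1L\sum_{(Q,k)\text{ terminal}}k^{A'}\frac{\ell_Q^2}{|x_Q|^2}.$$

Sample the variables of all blocks of the system independently, and let $y$ be independent and uniform on $[-1,1]$. *Mark* every terminal cell, and mark each other cell independently with probability $e^{-k/40}$. Set $\eta_\infty=\eta_{k_1+1}$ and
$$V=\exp\Big(y+i\eta_\infty+\sum_b\Psi_b\Big).\tag{2.8}$$
By (2.7), $\sum_b|\Psi_b|\le1$. The following is our main estimate.

**Proposition 2.5.** *Let $h$ be a source supported in $B(0,r_0/2)$ and let $\epsilon\in(0,1)$. There is an event $\Omega$, whose definition involves $m$ only through $m^\circ$, such that*
$$\mathbb P(\Omega)\le\frac C{\epsilon^2}\Big(\frac{1+\mathcal C}L+e^{-\sqrt{k_1}}\Big),\qquad\mathbb E[\operatorname{Im}F(V);\Omega^c]\le C\Big(\epsilon+\frac1{k_0}\Big)\big(1+\mathbb E\operatorname{Im}F(V)\big).$$

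The next result, proved in Appendix B, finds a block system inside the Liouville measure.

**Proposition 2.6.** *Fix $r_0,r_1,\epsilon$ and a sufficiently large $k_0$. For large $\lambda$, let $k_1=\lfloor\lambda^{1/(2A)}\rfloor$. On an extension of the probability space there are a $\sigma$-field $\mathcal G$, an event $\mathcal E\in\mathcal G$ and, on $\mathcal E$, a $\mathcal G$-measurable measure $m$ with a $\mathcal G$-measurable block system, such that:*

1. *On $\mathcal E$, we have $\mathcal C\le Ck_0^{A'}/\epsilon$ and $\lambda M=\exp(\sum_b\Psi_b)\,m$. Given $\mathcal G$, the block variables are independent, with the laws of Section 2.4.*
2. *For every square $U\subset B(0,r_0/2)$, $\limsup_{\lambda\to\infty}\mathbb E[M(U);\mathcal E^c]\le\epsilon\,\mathbb EM(U)$.*
3. *Let $\varphi\in C_c^\infty(D)\setminus\{0\}$ vanish on $B(0,3r_1)$, and let $s\varphi$ be the projection of $X$ on $\varphi$ for the Dirichlet inner product. Then $s$ is independent of the collection formed by $X-s\varphi$, $\mathcal E$, the system and its variables.*

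### 2.6. Exploration of a block system

Sections 2.6–2.8 prove Proposition 2.5. Give the cells distinct times $T_\kappa\in(|x_Q|+2\ell_Q,|x_Q|+3\ell_Q)$, with each cell earlier than its parent. This is possible because $B(x_Q,2\ell_Q)$ increases with $Q$. Put $I_\kappa=[|x_Q|-2\ell_Q,T_\kappa)$.

At time $t\in[r_0,r_1]$, a block of $\kappa$ is *hidden* if $t<T_\kappa$ and either the block is weak or $\kappa$ is marked. Let $\mathcal F_t$ be generated by $y$, the marks and the variables of the blocks that are not hidden. Let $\mathcal F_t^+$ contain all the fine variables as well.

Let $V_t$ be obtained from (2.8) by making the hidden blocks absorbing and setting their fine variables to $0$. Let $g_t$ solve (2.2) with measure $m^\circ$, potential $V_t$ and source $h$. We write $F^\circ$ for $F$ computed with $m^\circ$, and set
$$\rho_t=\operatorname{Im}F^\circ(V_t),\qquad\Phi_b=\eta_b\int\phi_b|g_t|^2dm,\qquad\Phi_\infty=\eta_\infty\int|g_t|^2dm^\circ.$$
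We have $|V_t|\asymp1$ and $0<\arg V_t\le1$. So (2.3) gives
$$\rho_t\asymp\Phi_\infty+\sum_{b\text{ hidden}}\Phi_b.\tag{2.9}$$
If $\kappa$ has level $k$ and $t<T_\kappa$, then $\operatorname{Im}V_t\ge c\eta_{k+1}$ on $B_\kappa$. This absorption comes from the weak block of the parent, or from $\eta_\infty$ if $k=k_1$. Therefore
$$\sum_{\kappa\text{ of level }k,\ t<T_\kappa}\|g_t\|_{B_\kappa}^2\le Ck\eta_{k+1}^{-1}\rho_t.\tag{2.10}$$

The terminal cells form a barrier. Take the strong blocks of the terminal cells whose squares meet the circle $|x|=t$. They are hidden. Let $\chi$ be $\mathbf 1_{B(0,t)}$ times the product of their functions $1-\chi_0$. The product vanishes near the circle, so $\chi$ is smooth, and $\chi=1$ on the support of $h$.

Let $g_1,g_2$ be solutions with source $h$, each for the measure $m$ or $m^\circ$ and for a potential with imaginary part at least $c\operatorname{Im}V_t$. Let $F_1,F_2$ be the corresponding values of $F$. Applying the second part of Lemma 2.2 to each support of $\chi_0$, and then (2.3), we get
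$$\int|\nabla\chi|\,|g_1|\,|\nabla g_2|\,dx\le e^{-k_0}(\operatorname{Im}F_1+\operatorname{Im}F_2).\tag{2.11}$$

We now show that $V_t$ describes the conditional mean of the resolvent and of its first derivatives.

**Lemma 2.7.** *For each hidden $b$, let $\Theta_b,\Theta_b'$ be $\mathcal F_t^+$-measurable functions with values in the real symmetric matrices of norm at most $1$. Set*
$$\theta=\sum_{b\text{ hidden}}(\eta_b\phi_b\Theta_b+W_b\Theta_b'),\qquad\theta_t=\sum_{b\text{ hidden}}\eta_b\phi_b(\Theta_b+i\Theta_b').$$
*Then, with $g=G_Vh$,*
$$\big|\mathbb E[F(V)\mid\mathcal F_t^+]-F^\circ(V_t)\big|+\Big|\mathbb E\Big[\int g\cdot\theta g\,V\,dm\,\Big|\,\mathcal F_t^+\Big]-\int g_t\cdot\theta_tg_t\,V_t\,dm\Big|\le\frac{C\rho_t}{k_0}.$$

*Proof.* Call two functions $H,\tilde H$ *$(\delta,r)$-close* if they are holomorphic near the disc $|z|\le r$ and satisfy $|H-\tilde H|\le\delta\operatorname{Im}(H+\tilde H)$ on it. Cauchy's formula and the mean value property then give
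$$|H'(0)-\tilde H'(0)|\le(\delta/r)\operatorname{Im}(H+\tilde H)(0).$$

For $k_0\le k\le k_1+1$, let $H_k(z)$ be the conditional mean, given $\mathcal F_t^+$, of $F(V(1+z\theta))$ after the hidden blocks of level at least $k$ have been made absorbing, both in $V$ and in $\theta$.

To compare $H_k$ and $H_{k+1}$, let each hidden block of level $k$ independently keep its true $W_b$ with probability $q$, and be absorbing otherwise. Call the resulting mean $H(q,z)$. Let $\mathfrak a$ be $\eta_\infty$ plus the sum of $\eta_b\phi_b$ over the hidden blocks of level greater than $k$. These blocks contribute at most $2\mathfrak a$ to $\|\theta\|$. The other hidden blocks contribute at most $1$, and only where $\mathfrak a\ge c\eta_{k+1}$. Hence, for $|z|\le c\eta_{k+1}$, the factor $1+z\theta$ at most halves the imaginary part of the potential. This remains true when one $W_b$ of level $k$ ranges over $\mathcal W$.

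The derivative $\partial_qH$ is a sum over the hidden blocks of level $k$ of the differences estimated in Lemma 2.4. Bound each infimum there by its value in the current configuration, and sum as in (2.10). This gives
$$|\partial_qH|\le Ck2^{-k}\eta_{k+1}^{-3}\operatorname{Im}H\le e^{-k/3}\operatorname{Im}H.$$
By Gronwall's lemma, $H_k$ and $H_{k+1}$ are $(2e^{-k/3},c\eta_{k+1})$-close.

In $H_{k_1+1}$ all hidden blocks are absorbing. We next replace $m$ by $m^\circ$. Testing each of the two equations against $\chi$ times the other solution shows that $F$ changes by $\pm\int\nabla\chi\cdot(g_1\nabla g_2-g_2\nabla g_1)\,dx$. By (2.11), the two functions of $z$ are $(Ce^{-k_0},c)$-close.

Finally, setting the hidden fine variables to $0$ changes the potential by at most $Ck_0^{-1}\operatorname{Im}V_t$. By (2.3) and (2.4), the two functions of $z$ are $(C/k_0,c)$-close.

We have reached $F^\circ(V_t(1+z\theta_t))$, and the ratios $\delta/r$ sum to at most $C/k_0$. All the imaginary parts at $z=0$ are therefore comparable to $\rho_t$. Comparing values and derivatives at $0$ proves the lemma. ∎

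In particular, writing $\bar\rho=\mathbb E\operatorname{Im}F(V)$, we have
$$\tfrac12\rho_t\le\mathbb E[\operatorname{Im}F(V)\mid\mathcal F_t^+]\le2\rho_t,\qquad\mathbb E\rho_t\le2\bar\rho.\tag{2.12}$$

### 2.7. Study of the absorbed flux

The weak blocks were needed for Lemma 2.7. We show here that, apart from rare ones, they absorb little flux.

Let $t<T_\kappa$. Let $\Phi_\kappa^*$ be the value that $\Phi_b$ would take for the strong block of $\kappa$ if $\kappa$ were marked, everything else being unchanged. Call $\kappa$ *resonant* at time $t$ if its weak block has $\Phi_b>e^{-k/20}\Phi_\kappa^*$. Marked cells are never resonant. Also let $\mathcal R_t=\{\Phi_\infty>(1+\rho_t)/k_0\}$.

**Lemma 2.8.** *We have $\mathbb P(\kappa\text{ is resonant at time }t)\le e^{-ck}$ and $\mathbb P(\mathcal R_t)\le Ce^{-\sqrt{k_1}}$.*

*Proof.* Suppose that $\kappa$ is unmarked, and let $\phi,\zeta,u_0$ refer to its strong block. Put $R=e^{k/100}$ and $\|w\|_\phi^2=\int\phi|w|^2dm$. Discarding an event of probability at most $1/R$, we assume $|\zeta|\le R$.

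Condition on everything except $u_0$. Then $V_t=V^x:=V^0e^{x\phi}$, where $x$ is uniform on an interval of length $2k^{-31}$. Call $x$ *exceptional* if there is a scalar function $w=G_{V^x}(\phi\psi)$, computed with $m^\circ$, such that $\|w\|_\phi=1$ and $\|\psi\|_\phi<1/R$.

Let $V^*$ and $g^*$ be the potential and the solution obtained by marking $\kappa$. We have $|V^x-V^*|\le CR\phi$. If $x$ is not exceptional, (2.4) gives $\|g_t\|_\phi\le CR^2\|g^*\|_\phi$. Since $\phi\ge1/2$ on the support of the weak block, that block has $\Phi_b\le CR^4\eta_k\sigma_k^{-1}\Phi_\kappa^*$. So $\kappa$ is not resonant.

It remains to count exceptional values. Take an $R^{-1/2}$-separated family of them in an interval $[x_*,x_*+R^{-1/4}]$, with associated functions $w$. By (2.3), $\int\operatorname{Im}V^x|w|^2dm^\circ\le1/R$. For two members of the family, Green's identity gives
$$\int\big(V^x-\overline{V^{x'}}\big)w\overline{w'}\,dm^\circ=O(1/R).$$
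Moreover, $\operatorname{Im}V^x\asymp\operatorname{Im}V^{x'}$ and
$$V^x-\overline{V^{x'}}=(x-x')\phi|V^{x_*}|\big(1+O(R^{-1/4})\big)+O(\operatorname{Im}V^x).$$
So in $L^2(\phi|V^{x_*}|m)$ the functions $w$ have norms of order $1$ and mutual inner products $O(R^{-1/4})$.

We also have $\|w\|_{B_\kappa}^2\le C/\eta_{k+1}$. By Lemma 2.3, each $w$ is within $Ck^{-1/2}$ of the span of the $\beta_{n_w,l}$, which has dimension at most $e^{C\sqrt k}$. A subfamily of at most $R^{1/4}$ functions has a Gram matrix of bounded operator norm. The squared norms of their projections on this span therefore sum to at most $Ce^{C\sqrt k}$. It follows that the whole family has at most $Ce^{C\sqrt k}$ members. Hence the proportion of exceptional values is at most $Ce^{C\sqrt k}R^{-1/4}$, which proves the first claim.

For the second claim, put $Z=e^{\sqrt{k_1}}$. The function $e^{-y}|V_t|$ does not depend on $y$. By property 5 of the system, the eigenvalues $\mu_j$ of $-\Delta$ in $L^2(e^{-y}|V_t|m^\circ)$ satisfy $\sum\mu_j^{-2}\le CZ^2$. So, with probability at least $1-C/Z$, they are all at distance at least $Z^{-3}$ from $e^y$. The solution operator $G$ for the real potential $|V_t|$ then has Hilbert–Schmidt norm at most $CZ^4$.

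Now $g_t=Gh+G((V_t-|V_t|)g_t)$ and $\big|V_t-|V_t|\big|\le C\operatorname{Im}V_t$. Since the $h_i$ are orthonormal, we obtain $\Phi_\infty\le C\eta_\infty Z^8(1+\rho_t)\le(1+\rho_t)/k_0$. ∎

Let $\mathcal S_t$ be the set of hidden blocks with $t\in I_\kappa$ that are strong or belong to a resonant cell. We claim that
$$\rho_t\le C\sum_{b\in\mathcal S_t}\Phi_b+C\rho_t\mathbf 1_{\mathcal R_t}+\mathrm{err}_t,\qquad \mathrm{err}_t\ge0,\quad\mathbb E\,\mathrm{err}_t\le\frac{C(1+\bar\rho)}{k_0}.\tag{2.13}$$

Indeed, consider the terms of (2.9). Hidden blocks with $t\notin I_\kappa$ are supported where $\chi=0$. Testing the equation of $g_t$ against $(1-\chi)\bar g_t$ and using (2.11), we see that they contribute at most $Ce^{-k_0}\rho_t$.

Next, $\Phi_\kappa^*$ is independent of the mark of $\kappa$. The mean contribution of the weak blocks of nonresonant cells is therefore at most
$$\sum_\kappa e^{-k/20}\,\mathbb E\Phi_\kappa^*\le\sum_\kappa e^{-k/40}\,\mathbb E[\Phi_\kappa^*;\kappa\text{ marked}]\le Ce^{-k_0/40}\,\mathbb E\rho_t.$$
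The term $\Phi_\infty$ is handled by the definition of $\mathcal R_t$. This proves (2.13).

### 2.8. Proof of Proposition 2.5

For $b\in\mathcal S_t$, take $n=n_w$ if $b$ is weak and $n=n_s$ if $b$ is strong. Define the complex symmetric matrices
$$\Gamma_{b,l}=\int\beta_{n,l}\,\phi_b\,g_tg_t^T\,V_t\,dm.$$
By Lemma 2.3 and the Cauchy–Schwarz inequality, replacing $g_t$ by the constant $g_l$ changes these matrices by at most $Ck^{-1/2}\int(\phi_b+2^{-k}\mathbf 1_{B_\kappa})|g_t|^2dm$ in total. After this replacement there is no cancellation, because $\|g_lg_l^T\|=|g_l|^2$ and $\operatorname{Re}V_t\ge c$. Hence
$$\eta_b\sum_l\|\Gamma_{b,l}\|\ge c\,\Phi_b-2^{-k}\|g_t\|_{B_\kappa}^2.\tag{2.14}$$

Let $\mathbf G$ be the matrix $(\int h_i\,G_Vh_j\,dm)_{i,j}$. By (2.3), $\operatorname{Im}\mathbf G$ is positive semidefinite, so $\|\operatorname{Im}\mathbf G\|\le\operatorname{Im}F(V)$. We correlate it with
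$$\mathcal Y_t=\sum_{b\in\mathcal S_t}\delta_n^{-1}\sum_l\frac{u^b_{n,l}\operatorname{Im}\Gamma_{b,l}+v^b_{n,l}\operatorname{Re}\Gamma_{b,l}}{\|\Gamma_{b,l}\|},\qquad\text{where }0/0=0.$$
This is a linear function of hidden fine variables, with $\mathcal F_t$-measurable coefficients.

A uniform variable on $[-1,1]$ satisfies $\mathbb E[uf(u)]=\mathbb E[\frac{1-u^2}2f'(u)]$. Together with (2.4), this gives
$$\mathbb E[\langle\mathcal Y_t,\operatorname{Im}\mathbf G\rangle\mid\mathcal F_t]=\operatorname{Im}\mathbb E\Big[\int g\cdot\theta g\,V\,dm\,\Big|\,\mathcal F_t\Big].$$
Here $\theta$ is as in Lemma 2.7, with $\Theta_b=\Theta_b'=0$ for $b\notin\mathcal S_t$, and otherwise
$$\Theta_b=\sum_l\beta_{n,l}\frac{1-u_{n,l}^2}2\,\frac{\operatorname{Im}\Gamma_{b,l}}{\|\Gamma_{b,l}\|},\qquad\Theta_b'=\sum_l\beta_{n,l}\frac{1-v_{n,l}^2}2\,\frac{\operatorname{Re}\Gamma_{b,l}}{\|\Gamma_{b,l}\|}.$$
By Lemma 2.7, the conditional expectation equals $\frac13\sum_{b\in\mathcal S_t}\eta_b\sum_l\|\Gamma_{b,l}\|+O(\rho_t/k_0)$. Using (2.14), (2.10) and (2.13), and enlarging $\mathrm{err}_t$ within the same bound, we obtain
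$$\mathbb E[\langle\mathcal Y_t,\operatorname{Im}\mathbf G\rangle\mid\mathcal F_t]\ge c\rho_t-C\rho_t\mathbf 1_{\mathcal R_t}-\mathrm{err}_t.\tag{2.15}$$

We now average over $t$ with the probability measure $\omega(dt)=dt/(Lt)$ on $[r_0,r_1]$. This preserves the correlation (2.15) and makes the variance small.

Let $\mathcal Y_{t,\kappa}$ be the part of $\mathcal Y_t$ coming from $\kappa$, and let $\Sigma_\kappa(t)$ be the sum of the norms of its coefficients. Both vanish unless $t\in I_\kappa$. A block contributes at most $Ck2^{7n}$ to $\Sigma_\kappa(t)$. This is at most $k^{A'/2}$ for a strong block and $e^{C\sqrt k}$ for a weak one. By Lemma 2.8 and the choice of the marks,
$$\mathbb E\,\Sigma_\kappa(t)^2\le Ck^{A'}\mathbf 1_{\{\kappa\text{ terminal}\}}+Ce^{-ck}.$$
Define
$$\mathcal Z_t=\sum_{\kappa:\,T_\kappa\le t}\int\mathcal Y_{r,\kappa}\,\omega(dr),\qquad\mathcal V_t=\sum_\kappa\Big(\int_{r_0}^t\Sigma_\kappa\,d\omega\Big)^2+\int_{r_0}^t\mathbf 1_{\mathcal R_r}\,\omega(dr).$$
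The process $\mathcal V$ is continuous and adapted, and $\mathcal Z$ is a martingale with $\mathbb E\|\mathcal Z_{r_1}\|^2\le\mathbb E\mathcal V_{r_1}$.

We have $\omega(I_\kappa)\le C\ell_Q/(L|x_Q|)$. Since the dimension is two, the squares of one level satisfy $\sum\ell_Q^2/|x_Q|^2\le CL$. Therefore
$$\mathbb E\mathcal V_{r_1}\le C(1+\mathcal C)/L+Ce^{-\sqrt{k_1}}.$$
Let $\tau$ be the first time at which $\|\mathcal Z_t\|\ge\epsilon$ or $\mathcal V_t\ge\epsilon^2$, with $\tau=r_1$ if there is none. Set $\Omega=\{\tau<r_1\}$. This definition involves only $m^\circ$, and the bound on $\mathbb P(\Omega)$ follows from the inequalities of Doob and Markov.

Put $\mathcal Z^*=\int_{r_0}^\tau\mathcal Y_t\,\omega(dt)$. Multiply (2.15) by $\mathbf 1_{\{t<\tau\}}$ and integrate. By (2.12) and the bound $\mathcal V_\tau\le\epsilon^2$,
$$\mathbb E\langle\mathcal Z^*,\operatorname{Im}\mathbf G\rangle\ge c\,\mathbb E[\operatorname{Im}F(V);\Omega^c]-C\epsilon^2\bar\rho-C(1+\bar\rho)/k_0.$$

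For an upper bound, note that a jump of $\mathcal Z$ at time $\tau$ has norm at most $\mathcal V_\tau^{1/2}$, so $\|\mathcal Z_\tau\|\le2\epsilon$. Given $\mathcal F_\tau$, the difference $\mathcal Z^*-\mathcal Z_\tau$ is a linear function of the fine variables that are still hidden, with second moment at most $\epsilon^2$. The filtration changes at only finitely many deterministic times, so (2.12) also holds at time $\tau$. Hence
$$\mathbb E\langle\mathcal Z^*,\operatorname{Im}\mathbf G\rangle\le\mathbb E\big[\|\mathcal Z^*\|\operatorname{Im}F(V)\big]\le2\,\mathbb E\big[\|\mathcal Z^*\|\rho_\tau\big]\le C\epsilon\bar\rho.$$
Comparing the two bounds completes the proof. ∎

### 2.9. Proof of Theorem 2.1

*Choice of parameters.* Fix $K\ge1$ and let
$$\mathcal A=\Big\{\mathcal N(1000\lambda)\le K\lambda,\ \sum_n\lambda_n^{-2}\le\lambda\Big\}.$$
Write $\sum'$ for the sum over the $n$ with $\lambda<\lambda_n\le2\lambda$. We choose, in this order:

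- a finite union $D'\subset D$ of closed dyadic squares, and a small $r_1$;
- $\epsilon\in(0,1)$, and a large $k_0\ge1/\epsilon$;
- $L$ so large that, for large $\lambda$, Proposition 2.5 gives $\mathbb P(\Omega)\le\epsilon$ for the cost allowed in Proposition 2.6;
- any large $N$ with $2^{-N}\le r_0/2$, where $r_0=e^{-L}r_1$.

Let $U\subset D'$ be a square of generation $N$, and apply Proposition 2.6 with the origin at its center. Note that $m=\lambda M$ on $U$. By compactness, we can choose a source $h$ supported in $U$, depending only on $m|_U$, such that
$$\int_Uf^2dm\le\sum_i\Big(\int fh_i\,dm\Big)^2+\lambda^{-1}\int|\nabla f|^2dx\qquad\text{for all real }f\in H_0^1(D).$$
Put $w_n=\lambda^{-1}\sum_i(\int f_nh_i\,dm)^2$. Then $w_n\le\nu_n(U)$, and $w_n\ge\nu_n(U)-2/\lambda$ if $\lambda_n\le2\lambda$. For the potential (2.8),
$$F(V)=\sum_n\frac{w_n}{\lambda_n/\lambda-e^{y+i\eta_\infty}}.\tag{2.16}$$

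On $\mathcal E$, let $\Omega$ be given by Proposition 2.5, applied conditionally on $\mathcal G$. Fixing all variables other than $y$, we view $\Omega$ as a subset of $[-1,1]$. Let $\pi(x)$ be the proportion of $[x,x+\eta_\infty]$ that lies in $\Omega$, and let $\pi_n=\pi(\ln(\lambda_n/\lambda))$. Then
$$\min(\nu_n(U),M(U))\le\mathbf 1_{\mathcal E}(1-\pi_n)\nu_n(U)+\mathbf 1_{\mathcal E}\pi_nM(U)+\mathbf 1_{\mathcal E^c}M(U).\tag{2.17}$$

*Eigenvalues outside $\Omega$ give little mass to $U$.* The function $y\mapsto\operatorname{Im}(\mu-e^{y+i\eta_\infty})^{-1}$ is positive. Its integral over $[-1,1]$ is at most $C$ for all $\mu>0$, and at most $C\eta_\infty\mu^{-2}$ for $\mu>10$. If $1<\mu\le2$, it is at least $c/\eta_\infty$ on $[\ln\mu,\ln\mu+\eta_\infty]$.

On $\mathcal E$, the eigenvalues for $m$ and for $\lambda M$ are within a factor $e$ of each other. So $\mathcal A\cap\mathcal E$ is contained in a $\mathcal G$-measurable subset of $\mathcal E$ on which $\mathcal N(10\lambda)\le K\lambda$ and $\sum\lambda_n^{-2}\le C\lambda$. Apply Proposition 2.5 on this subset, and use (2.16) and $\eta_\infty\lambda^3\to0$. For large $\lambda$ we get
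$$\mathbb E\Big[\mathbf 1_{\mathcal A\cap\mathcal E}{\sum}'(1-\pi_n)\nu_n(U)\Big]\le C\epsilon\,\mathbb E\sum_{n\le K\lambda}\nu_n(U)+CK.\tag{2.18}$$

*Few eigenvalues fall in $\Omega$.* Choose $\varphi_U\in C_c^\infty(D)$ with values in $[0,1]$, equal to $0$ on $B(x_U,3r_1)$ and to $1$ on $D'\setminus B(x_U,4r_1)$. We can bound its Dirichlet norm in terms of $D,D',r_1$ alone. Below, $C'$ denotes constants depending on these and on $\gamma$. The Gaussian coefficient $s$ of Proposition 2.6(3) has density at most $C'$.

Condition on $X-s\varphi_U$, $\mathcal E$, the system, its variables and the marks. This fixes $M(U)$ and the set $\Omega$, and leaves the law of $s$ unchanged. Each $\ln\lambda_n$ is a nonincreasing Lipschitz function of $s$, and first-order perturbation theory gives
$$\frac{d}{ds}\ln\lambda_n=-\gamma\,\nu_n(\varphi_U)\qquad\text{for almost every }s.$$
This holds for any choice of eigenbasis, because two analytic eigenvalue branches either coincide or meet at isolated points. By a change of variables, $\gamma\int\pi_n\nu_n(\varphi_U)\,ds\le\int\pi(x)\,dx$, which is the length of $\Omega$. On $\mathcal A$, only indices $n\le K\lambda$ occur in $\sum'$. Hence
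$$\mathbb E\Big[\mathbf 1_{\mathcal A\cap\mathcal E}M(U){\sum}'\pi_n\nu_n(\varphi_U)\Big]\le C'K\lambda\,\mathbb E[M(U);\mathcal E\cap\Omega]\le C'K\lambda\epsilon\,\mathbb EM(U).\tag{2.19}$$

*Proof of (2.1).* Multiply (2.17) by $\nu_n(\varphi_U)\le1$ and sum over $n$ and $U$. By (2.18), (2.19) and Proposition 2.6(2),
$$\limsup_{\lambda\to\infty}\frac1\lambda\mathbb E\Big[\mathbf 1_{\mathcal A}{\sum}'\sum_{U\subset D'}\min(\nu_n(U),M(U))\,\nu_n(\varphi_U)\Big]\le C'K\epsilon.$$

Let $O_n=\sum_{U\subset D'}\min(\nu_n(U),M(U))$ and $\varpi=\sup_xM(B(x,5r_1))$. Then $\nu_n(\varphi_U)\ge O_n-\varpi$, so the inner sum is at least $O_n^2-\varpi$. Also $\mathcal O_N(\nu_n)\le O_n+M(D\setminus D')$. The measure $M$ has no atoms and $\mathbb EM(D)<\infty$. Letting $\epsilon\to0$, then $r_1\to0$, then $D'\uparrow D$, and using the Cauchy–Schwarz inequality, we find that for every $K$,
$$\lim_{N\to\infty}\limsup_{\lambda\to\infty}\frac1\lambda\mathbb E\Big[\mathbf 1_{\mathcal A}{\sum}'\mathcal O_N(\nu_n)\Big]=0.\tag{2.20}$$

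By the Weyl law, we can choose an integer $a$ and then $K$ so that, for large $n$, the following holds with probability as close to $1$ as we wish: $\lambda_{j_n}\in(2^{-a}n,2^an]$, and $\mathcal A$ occurs for each $\lambda=2^in$ with $|i|\le a$. Summing (2.20) over these values of $\lambda$ gives (2.1).

*The consequences.* The quantity $\mathcal O_N(\nu)$ is lower semicontinuous in $(M,\nu)$. It bounds the total mass of $\nu\wedge M$, since $M$ does not charge the boundaries of dyadic squares. This gives item 1.

For item 2, choose $N_i$ and $n_i$ such that $\mathbb P(\mathcal O_{N_i}(\nu_{j_n})>2^{-i})\le2^{-i}$ for $n\ge n_i$. Let $\mathcal J_I$ be the set of $j$ such that $\mathcal O_{N_i}(\nu_j)\le2^{-i}$ whenever $i\ge I$ and $n_i\le j$. Every weak limit along $\mathcal J_I$ is singular. The sets $\mathcal J_I$ increase with $I$, and $\mathbb P(j_n\notin\mathcal J_I)\le2^{1-I}$. By Fatou's lemma, their upper densities tend to $1$ almost surely.

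Item 3 follows from
$$\int|f_j|\,dM\le\sum_U\sqrt{\nu_j(U)M(U)}\le\sqrt{\mathcal O_N(\nu_j)\,(1+M(D))}.\qquad∎$$

## Appendix A: Local estimates

We work in the coordinates of the cell and put $Z=e^{\sqrt k}$. The Neumann Green function of a square $S$ of side $r$ is bounded by $C\ln(4r/|x-x'|)$. Let $g_S$ be the Lebesgue mean of $g$ on $S$. Schur's test gives, for any measure $\pi$ on $S$,
$$\int_S|g-g_S|^2d\pi\le C\Big(\sup_{x\in S}\int_S\ln\frac{4r}{|x-x'|}\,\pi(dx')\Big)\int_S|\nabla g|^2dx.\tag{A.1}$$
By (2.6), the supremum is at most $CZr^\alpha$ for $\pi=m$, and at most $C\ln(Z/r)$ for $\pi=m/m(S)$. The second bound and the usual Poincaré inequality give
$$r^{-2}\int_S|g|^2dx\le C\ln(Z/r)\int_S|\nabla g|^2dx+\frac C{m(S)}\|g\|_S^2.\tag{A.2}$$

*Proof of Lemma 2.2.* For $0<s\le k^{-5}$, let $E(s)$ be $\int|\nabla g|^2dx+\int|g|^2dm$, with both integrals taken over the $s$-neighborhood of $U$. Put $E_0=\|g\|_{U^+}^2+\|\psi\|_{U^+}^2$.

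Let $\chi$ be a cutoff equal to $1$ on the $s$-neighborhood and to $0$ outside the $(s+\delta/2)$-neighborhood, with $|\nabla\chi|\le2/\delta$. Testing (2.2) against $\chi\bar g$ produces the term $T=\int\bar g\,\nabla g\cdot\nabla\chi\,dx$. The real part of the identity gives $E(s)\le CE_0+|T|$. Cover the support of $\nabla\chi$ by grid squares of side $r\le\delta/4$ and apply (A.2). This gives
$$|T|\le\frac{Cr}\delta\Big(\ln(Z/r)\,E(s+\delta)+\sum_S\frac{\|g\|_S^2}{m(S)}\Big).$$

First take $r=(\delta/Z)^2$. By (2.6), $E(s)\le\frac12E(s+\delta)+(Z/\delta)^CE_0$. Iterating with geometrically decreasing steps $\delta$, of ratio close enough to $1$, yields $E(k^{-5}/2)\le Z^CE_0$.

Next take $\delta=k^{-7}$ and $r=2k^{-50}$. Now $m(S)\ge1$, so $|T|\le k^{-41}E(s+\delta)$. After $k$ steps we get
$$E(k^{-7})\le CE_0+k^{-41k}Z^CE_0\le CE_0.$$

In the absorbing case, the imaginary part of the identity gives $\int\chi|g|^2dm\le k^{31}|T|$. The real part then gives $E(s)\le Ck^{-10}E(s+\delta)$, so $E(k^{-7})\le k^{-9k}Z^CE_0$.

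In both cases, (A.2) with $r=2k^{-50}$ bounds $\int_U|g|^2dx$ by $E(k^{-7})$. ∎

*Proof of Lemma 2.3.* Let $S_l$ be the square of side $2^{1-n}$ that supports $\beta_{n,l}$, and take $g_l=g_{S_l}$. For $n=n_w$, (A.1) and Lemma 2.2 give, for $1\le i\le k$,
$$\sum_l\int\beta_{n,l}\,\chi_i\,|g-g_l|^2dm\le CZ2^{-\alpha n}\int\chi_{i+1}(|g|^2+|\psi|^2)\,dm.$$
Multiply by $2^{-i}$ and sum over $i$, using $\sum_i2^{-i}\chi_{i+1}\le2\phi+2^{-k}\mathbf 1_{B_\kappa}$.

For $n=n_s$, take instead $g_l=0$ when $S_l\subset\{\chi_0=1\}$. By the second part of Lemma 2.2, these squares contribute at most $2e^{-10k}\int\phi|g|^2dm$. Every other $S_l$ that meets the support of $\phi$ lies in the tame ring. There the previous argument applies with $k^{2A}$ in place of $Z$. ∎

## Appendix B: Existence of block systems

We prove Proposition 2.6. Choose $n_1$ with $2^{-n_1}\le r_0/100$, and let $\mathcal Q$ be the union of the squares of generation $n_1$ that meet $\{r_0\le|x|\le r_1\}$. All squares below lie in $\mathcal Q$ and have generation at least $n_1$.

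### Decomposition of the field

Let $\mathsf k$ be the self-convolution of the indicator of the unit disc, normalized by $\mathsf k(0)=1$. Let $(X_n)_{n\in\mathbb Z}$ be independent stationary Gaussian fields with covariances $\int_{2^{n-1}}^{2^n}\mathsf k(ux)\,du/u$. Their sum is a whole-plane GFF modulo constants. The fields $X_n(2^{-n}\cdot)$ have a common law, with variance $\ln2$, range of dependence $4$ and $1/4$-Hölder paths. The Fourier transform of $\mathsf k$ is proportional to $J_1(|\omega|)^2/|\omega|^2$, so their spectral density is at least $c(1+|\omega|)^{-3}$.

Let $Y$ be the Gaussian element of $L^2(B(0,2))$ whose Cameron–Martin space is $H_0^2(B(0,2))$ with norm $\|\Delta f\|_2$. To every possible block $b$, attach an independent copy $Y_b$ of $c_*k^{-2}Y$, in the coordinates of its cell.

Consider the sum of the $Y_b$ over all blocks whose square has generation $n-1$. The discs have bounded overlap and $\sum_k(k+1)k^{-4}<\infty$. So, after rescaling, the Cameron–Martin space of this sum embeds in $H^2(\mathbb R^2)$ with norm at most $Cc_*$. For small $c_*$, its covariance is therefore dominated by that of $\gamma X_n$. We may thus write $\gamma X_n=X_n'+\sum_bY_b$ with independent terms.

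Next we extract $\Psi_b$ from $Y_b$. Restrict the law of $Y_b$ to $\{\|Y_b\|_2\le1\}$, which loses mass at most $e^{-ck^4}$, and convolve it with the law of $\Psi_b$. By the Cameron–Martin formula and (2.7), the result has density at most
$$\mathbb E\exp\big(Ck^4\|\Psi_b\|_{C^4}\big)\le1+Ck^{20}\eta_b\ln(1/\eta_b)$$
with respect to the law of $Y_b$. Hence we can write $Y_b=Y_b^0+I_b\Psi_b$, where $I_b\in\{0,1\}$ and $(Y_b^0,I_b)$ is independent of the variables that define $\Psi_b$. Moreover, $\mathbb P(I_b=0)$ is at most $e^{-ck}$ for weak blocks and at most $1/k$ for strong blocks.

By the Markov property, we can realize $X$ as the zero-boundary part of $\sum X_n$ in $B(0,3r_1)$, plus an independent field $X^{\rm out}$ which is harmonic in that ball. Changing one $Y_b$ then changes $\gamma X$ by the same function. On $\bar B(0,2r_1)$,
$$X=R+\sum_{n>n_1}X_n,$$
where $R$ is continuous. The function $R$ is determined by $X^{\rm out}$, the layers $n\le n_1$, and the other layers outside $B(0,3r_1)$. It is therefore independent of the layers $n>n_1$ on $B(0,2r_1)$ together with all variables attached to blocks. On this ball, for each $n\ge n_1$,
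$$M=c_0\,2^{-n\gamma^2/2}\exp\Big(\gamma R+\gamma\sum_{n_1<j\le n}X_j\Big)M^{(n)},$$
where $c_0$ is a constant and $M^{(n)}$ is the normalized chaos of $\sum_{j>n}X_j$.

### Selection of the cells

We define heights and active cells by induction on the generation. For $Q$ of generation $n$, the *height* is
$$S(Q)=\ln(c_0\lambda)-\Big(2+\frac{\gamma^2}2\Big)n\ln2+\Big(\gamma R+\gamma\sum_{n_1<j\le n}X_j-\sum_bI_b\Psi_b\Big)(x_Q),$$
where $b$ runs over all blocks of the active cells of generation less than $n$.

For $k_0\le k\le k_1$, let $\mathcal P_k$ be the set of maximal squares with $S(Q)\le A\ln k$. For $Q\in\mathcal P_k$, the cell $(Q,k)$ is *active* if $B(x_Q,2\ell_Q)$ meets at most $k$ of the discs $B(x_{Q'},2\ell_{Q'})$ with $Q'\in\mathcal P_k$ and $\ell_{Q'}\ge\ell_Q$. Each point then lies in at most $k$ active discs of level $k$. By (2.7), the sum of $|\Psi_b|$ over all blocks of active cells is at most $1$. Let $m'=\exp(-\sum I_b\Psi_b)\lambda M$, where the sum is over these blocks.

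A cell $(Q,k)$ with $Q\in\mathcal P_k$ is *good* if it is active, its weak block has $I_b=1$, and it has a strong block with $I_b=1$ such that, for every function $|w|\le1$, the measure $e^wm'$ is regular and makes the ring of that block tame. We select the innermost such strong block. The other cells are *bad*.

The system consists of the good cells $(Q,k)$ such that, for every $k'>k$, the square of $\mathcal P_{k'}$ containing $Q$ also gives a good cell. A cell of the system is terminal if $k=k_0$ or if $Q$ contains the square of a bad cell of level $k-1$.

These choices do not change when the variables defining $\Psi_b$ are modified for blocks of active cells. Let $\mathcal G$ be generated by the system and by all the data except the variables defining $\Psi_b$ for the blocks of the system. Given $\mathcal G$, the latter keep their product law.

Define $m$ by $\lambda M=\exp(\sum\Psi_b)m$, summing over the blocks of the system. Properties 1–3 of a block system hold. Property 4 holds as soon as the $\mathcal P_k$ are finite partitions of $\mathcal Q$ and all cells of level $k_1$ are good.

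### Probability of a bad cell

Let $M^*$ be a copy of $M^{(0)}$, and let $\xi(q)=(2+\frac{\gamma^2}2)q-\frac{\gamma^2}2q^2$. We use the standard estimate [RV]
$$\mathbb E\,M^*(B(x,r))^q\le C_q\,r^{\xi(q)}\qquad(r\le1,\ -\infty<q<4/\gamma^2).\tag{B.1}$$
Fix $q_0\in(1,4/\gamma^2)$, so that $\xi(q_0)>2$. Summing (B.1) over dyadic grids, with $q=q_0$ and $q=-1$, shows that for small enough $\alpha$ the variables
$$\sup_{|x|\le3,\,r\le1}\frac{M^*(B(x,r))}{r^\alpha}\qquad\text{and}\qquad\sup_{|x|\le3,\,r\le1}\frac{r^{1/\alpha}}{M^*(B(x,r))}\tag{B.2}$$
are integrable. This fixes $\alpha$.

From now on we condition on $R$ and take $\lambda$ large, depending on $R$. The constants $C_1,C_2,C_3$ do not depend on $A$. The expected number of depth-$i$ descendants of a given square at whose center the next $i$ layers satisfy $\gamma\sum X_j-(2+\frac{\gamma^2}2)i\ln2\ge-x$ is at most
$$e^{q_0x}\,2^{-i(\xi(q_0)-2)}.\tag{B.3}$$
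Hence the $\mathcal P_k$ are almost surely finite partitions. Also, with probability tending to $1$, all their squares have generation at most $C_3\log_2\lambda$. Write $Q_k(z)$ for the square of $\mathcal P_k$ that contains $z$.

**Lemma B.1.** *For every $\vartheta>0$, if $A$ is large enough, then for all $z\in\mathcal Q$ and $k_0\le k\le k_1$,*
$$\mathbb P\big((Q_k(z),k)\text{ is bad}\mid R\big)\le C_{A,\vartheta}\,k^{-\vartheta A}.$$

*Proof.* Choose $n_2\ge n_1+1$ such that $R$ oscillates by at most $1$ on discs of radius $10\cdot2^{-n_2}$. Except with probability $e^{-c\ln^2\lambda}$, where this $c$ depends on $n_2$, no square of generation at most $n_2$ has height at most $\frac12\ln\lambda$. For large $\lambda$ this exception is negligible.

*The coarse layers.* Let $\tau$ be the generation of $Q_k(z)$. Let $\tilde S_n$ be defined like a height of generation $n$, but evaluated at $z$ and without the terms $I_b\Psi_b$. It is a Gaussian random walk with negative drift. Its expected number of visits to an interval of length $x\ge1$ is therefore at most $Cx$.

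Let $H_j$ be $1$ plus the $C^{1/4}$ norm of $X_j(z+2^{-j}\cdot)$ on $B(0,10)$. These variables are i.i.d. with Gaussian tails. If $Q'$ has generation $n\ge n_2$ and center within $10\cdot2^{-n}$ of $z$, then
$$|S(Q')-\tilde S_n|\le C\sum_{n_1<j\le n}2^{-(n-j)/4}H_j.\tag{B.4}$$
Put $H^*=\max_{n_1<j\le\tau}H_j/\sqrt{1+\tau-j}$. Applying (B.4) at generations $\tau$ and $\tau-1$ gives $|\tilde S_\tau-A\ln k|\le CH^*$.

Suppose that $H^*>\ln k$ and that the maximum is attained at $j$. Then $H_j>\ln k$, $1+\tau-j\le H_j^2$, and $H_{j'}\le H_j$ for $j\le j'\le\tau$. It follows that $|\tilde S_{j-1}-A\ln k|\le CH_j^3$. Since $H_j$ is independent of $\tilde S_{j-1}$, summing over $j$ bounds the probability of this event by
$$C\,\mathbb E[H_j^3;H_j>\ln k]\le Ce^{-c\ln^2k}.$$
We assume from now on that $H^*\le\ln k$.

*Activity.* If the cell is not active, some nearby square of $\mathcal P_k$ has generation $\tau-i$ with $i\ge ck$. Apply (B.4) to this square and to the ancestor of $Q_k(z)$ of the same generation. We find that $\tilde S_{\tau-i}$ and $\tilde S_\tau$ are both within $C\sqrt i\ln k$ of $A\ln k$. Because of the drift, this has probability at most $\sum_{i\ge ck}C\sqrt i\,(\ln k)\,e^{-ci}$.

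*Regularity.* In the coordinates of the cell, the measure $\lambda M$ on $B(0,4)$ has a density between $k^{A-C_1}$ and $k^{A+C_1}$ with respect to a copy of $M^*$. This copy is independent of the first $\tau$ layers, since $\tau$ is a stopping time. Take $A\ge2C_1+4$.

By (B.2), the first condition in (2.6) fails with probability at most $Ck^{2A}e^{-\sqrt k}$. By (B.1) with $q=-4\vartheta$ and a union bound, the second fails with probability at most $C_\vartheta k^{100-50\xi(-4\vartheta)-2\vartheta A}$. This is small enough if $A$ is large.

*Tameness.* Separate the first $\lceil5\log_2k\rceil$ layers of $M^*$, and let $M^{**}$ be the chaos of the remaining ones. By the Borell–TIS inequality, for large $A$, the sum of the separated layers is at most $A\ln k/(4\gamma)$ on $B(0,4)$, except with probability $k^{-cA^2}$.

When this bound holds, a ring is tame as soon as $M^{**}(B(x,r))\le kr^\alpha$ for $x$ in the ring and $r\le k^{-5}$. By (B.2) and the conditional Jensen inequality, this condition fails with probability at most $C/k$. The range of dependence of $M^{**}$ is smaller than the width of a ring. So, for every second strong ring, the events that this condition holds and that $I_b=1$ are independent, and each has probability at least $1/2$. They all fail with probability at most $C2^{-k/2}$.

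Finally, the weak block has $I_b=0$ with probability at most $e^{-ck}$. ∎

### The cost

Let $k>k_0$ and $i=\lceil C_2A\log_2k\rceil$. Use (B.3) on the event $\{H^*\le\ln k\}$. If $C_2$ is large enough in terms of $\gamma$, the probability that $Q_k(z)$ contains a square of $\mathcal P_{k-1}$ more than $i$ generations below it is at most $Ck^{-A'-2}$.

A terminal square of level $k$ without such a descendant contains a bad square of level $k-1$ whose area is at least $4^{-i}$ times its own. Choose $\vartheta>\max(2C_2+52/\alpha,\,4C_3)$, and fix $A$ by Lemma B.1. Integrating the two one-point bounds against $|z|^{-2}dz$ gives
$$\mathbb E\Big[\sum_{Q:\,(Q,k)\text{ terminal}}\frac{\ell_Q^2}{|x_Q|^2}\,\Big|\,R\Big]\le CL\big(k^{-A'-2}+4^ik^{-\vartheta A}\big)\le CLk^{-A'-2}.$$
At level $k_0$ the sum is at most $CL$. Therefore $\mathbb E[\mathcal C\mid R]\le Ck_0^{A'}$.

The probability that some cell of level $k_1$ is bad is at most $o(1)+O(\lambda^{2C_3}k_1^{-\vartheta A})$, which tends to $0$. Property 5 also holds with probability tending to $1$, because the norm in question is at most $e\lambda(\sum\lambda_n^{-2})^{1/2}$.

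Let $\mathcal E$ be the event that all cells of level $k_1$ are good, that property 5 holds, and that $\mathcal C\le Ck_0^{A'}/\epsilon$. Item 1 of Proposition 2.6 holds by construction. Given $R$, the cost is independent of $M(U)$ for $U\subset B(0,r_0/2)$, by the finite range of the layers. Markov's inequality and dominated convergence then give item 2.

For item 3, the coefficient $s$ is a function of $X^{\rm out}$ and is independent of $X^{\rm out}-s\varphi$. The construction of the system and of $\mathcal E$ uses $X^{\rm out}$ only on $B(0,3r_1)$, where $\varphi=0$. This completes the proof. ∎
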